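\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigadd}[bigthm]{Addendum}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{out}{Outline}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dq}{/\!\!/}

\begin{document}
\title{On finite $H$-spaces and closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected finite $H$-space has the homotopy type of a closed topological manifold if its dimension is not divisible by four, if its fundamental group is infinite, or if its fundamental group has $2$-rank at most two. No associativity is assumed. In particular, the product of any connected finite $H$-space with a circle is homotopy equivalent to a closed manifold.
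\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Finite $H$-spaces were among the first Poincar\'e duality spaces to arise with no manifold in sight. Browder showed that they satisfy duality \cite{B-torsion}, and Browder and Spanier showed that their Spivak fibrations are trivial \cite{BS}. Whether each of them has the homotopy type of a closed manifold was one of the questions that motivated surgery theory \cite{B-Aarhus}. It has stayed open, and for topological manifolds the whole difficulty lies in the fundamental group $\pi$.

Poincar\'e surgery puts the question in a succinct form. For the trivial fibration over $B\pi$, the Poincar\'e transversality sequence \cite{HV}, \cite{Klein}, \cite{Klein2} is split by framed manifolds. In high dimensions, framed Poincar\'e bordism is therefore
\[
\pi_d^s(B\pi_+)\oplus L_d(\Z\pi).
\]
A finite $H$-space determines an element of this group. Up to sign, its second coordinate is the obstruction to doing framed surgery. Our aim is to compute this coordinate from the multiplication, by homotopy theory.

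\subsection{The main theorem}
An \emph{$H$-space} is a connected space with a multiplication that has a two-sided unit up to homotopy. No associativity is required, not even on homology. It is \emph{finite} if it has the homotopy type of a finite complex. Its \emph{dimension} is its dimension as a Poincar\'e duality space.

\begin{bigthm}\label{A}
Let $X$ be a finite $H$-space of dimension $d$ with fundamental group $\pi$. Then $X$ has the homotopy type of a closed topological manifold, provided that at least one of the following holds:
\begin{enumerate}[(i).]
\item $d$ is not divisible by $4$;
\item $\pi$ is infinite;
\item $\pi\otimes\Z/2$ has rank at most two.
\end{enumerate}
\end{bigthm}

Thus the question has a positive answer for all $H$-spaces of odd rank, for all fundamental groups of odd order, and for $X\times S^1$ with $X$ arbitrary. In many cases the manifold can be taken smooth.

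\begin{bigadd}\label{B}
Suppose that $\pi$ is finite, with Sylow $2$-subgroup $G$. Then $X$ has the homotopy type of a closed, smooth, parallelizable manifold if
\begin{enumerate}[(i).]
\item $d\equiv 1\bmod 4$, or
\item $d\equiv 0\bmod 4$ and $G$ is cyclic or $\Z/2\times\Z/2$, or
\item $d\equiv 3\bmod 4$ and $G$ is trivial.
\end{enumerate}
\end{bigadd}

Theorem \ref{A} falls short of a complete answer in one case: $4$ divides $d$, and $\pi$ is finite and contains $(\Z/2)^3$. There we only confine the obstruction to the elementary abelian $2$-group of Theorem \ref{wall}(c). Nor do we decide whether the Kervaire invariants that obstruct smoothing vanish.

\subsection{The surgery obstruction}
Theorem \ref{A} rests on two calculations. In both, $X$ is a finitely dominated $H$-space of rank at least two, and $\pi$ is finite. The first controls Reidemeister torsion. Recall that a finite Poincar\'e complex is \emph{weakly simple} if the torsion of its duality map has determinant in $\pm\pi$.

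\begin{bigthm}\label{C}
$X$ has the homotopy type of a weakly simple finite Poincar\'e complex whose cellular basis defines the volume $v_X$ of Definition \ref{volume}.
\end{bigthm}

A degree one normal map from a framed manifold to $X$ then has an obstruction $\theta$ in Wall's weakly simple group $L'_d(\Z\pi)$. For $d$ odd, the rank of this group grows exponentially with the $2$-rank of $\pi$, and very little of it can be removed by changing the normal map. The second calculation is the heart of the paper.

\begin{bigthm}\label{D}
If $d\equiv1\bmod4$, then $\theta=0$. If $d\equiv3\bmod4$, then $\theta$ is the product of the Kervaire form with a loop in $X$.
\end{bigthm}

\subsection{Historical background}
Browder treated simply connected $H$-spaces, and obtained smooth manifolds when $d\not\equiv 2\bmod 4$ \cite{B-Aarhus}. Cappell and Weinberger obtained topological manifolds when $\pi$ is an odd $p$-group, or is infinite with cyclic $2$-torsion \cite{CW}. To our knowledge these are the best earlier results for general $H$-spaces. Theorem \ref{A} contains their topological conclusions.

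For finite \emph{loop} spaces the problem was solved by Bauer, Kitchloo, Notbohm and Pedersen, who produced smooth parallelizable manifolds \cite{BKNP}. They use the theory of $p$-compact groups to write $X$ as a circle fibration, which requires a classifying space. The $K$-theoretic side of the problem was studied by Mislin \cite{Mislin} and, for loop spaces, by Notbohm \cite{Notbohm}. As they do, we compare $p$-local Reidemeister torsion with a rational basis.

\subsection{Remarks on the method}
Without a maximal torus we look for a fibration in the other direction, with a product of lens spaces as base and a simply connected fiber. Steenrod operations usually prevent such a fibration from existing. We show that it does exist mod $2$ on the level of equivariant cochains. We also show that an integral version exists, which is enough for Theorem \ref{C}. This part refines Browder's work on coverings and on differential Hopf algebras \cite{B-cover}, \cite{B-dha}, and uses theorems of Lin and Kane.

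The decomposition of the cochains is not multiplicative. However, the defect breaks into one piece for each cyclic factor of $\pi$. Weiss's theorem on visible $L$-theory shows that each piece changes the relevant discriminant only by a unit from that factor. Such units cannot combine to give a nontrivial obstruction.

\begin{out}
Section \ref{s:prelim} fixes notation and quotes what we need. Section \ref{s:L} introduces a discriminant $\delta$ on the odd $L$-groups and finds its kernel. In section \ref{s:A} we deduce Theorem \ref{A} and Addendum \ref{B} from Theorems \ref{C} and \ref{D}. Section \ref{s:tool} contains two lemmas on differential Hopf algebras, which are used in section \ref{s:model} to model the cochains of $X$. Theorems \ref{C} and \ref{D} are proved in sections \ref{s:C} and \ref{s:D}.
\end{out}

\section{Preliminaries}\label{s:prelim}

We write $\Z_p$ and $\Q_p$ for the $p$-adic integers and numbers, and $\Sigma_2$ for the group which switches two factors.

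\subsection{$H$-spaces}
Let $X$ be a finitely dominated $H$-space. Its fundamental group $\pi$ is abelian, its connected coverings are $H$-spaces, and $\pi$ acts trivially on the homology of the universal cover $\tilde X$. The ring $H^*(X;\Q)$ is exterior on generators of odd degree, whose number is the \emph{rank} of $X$. If $X$ is finite, then it is a Poincar\'e complex with trivial Spivak fibration \cite{B-torsion}, \cite{BS}.

Suppose that $\pi$ is finite. In rank zero $X$ is contractible. In rank one it is homotopy equivalent to $S^3$, $S^7$, $\mathbb RP^3$ or $\mathbb RP^7$ \cite{B-higher}. In higher rank its dimension is at least $6$.

The one deep fact about $H$-spaces that we use is the following. Here $Q$ denotes indecomposables and $\beta$ is the Bockstein.

\begin{thm}[Lin \cite{Lin}, Kane \cite{Kane}]\label{LK}
Let $Y$ be a simply connected finite $H$-space. Then $QH^{\rm even}(Y;\F_2)=0$, and for odd $p$
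\[
QH^{\rm even}(Y;\F_p)=\sum_{n\ge 1}\beta P^n\,QH^{2n+1}(Y;\F_p).
\]
\end{thm}

\subsection{Hopf algebras}\label{ss:hopf}
A \emph{Hopf algebra} will be a finite dimensional, connected, graded commutative $\F_p$-algebra with a multiplicative, counital coproduct $\Delta$. The coproduct need not be coassociative. We write $\bar\Delta h=\Delta h-h\otimes1-1\otimes h$.

The following facts hold in this generality \cite{MM}. A Hopf algebra is a tensor product of monogenic algebras, so it satisfies Poincar\'e duality. It is free over any sub-Hopf algebra $S$, with quotient Hopf algebra $H\dq S$. If it is exterior on odd generators, then it has no nonzero primitives of even degree.

A \emph{differential} is a square zero map of degree one which is a derivation and a coderivation. The boundary of a non-cycle of least degree is primitive. Hence a Hopf algebra that is exterior on odd generators admits no nonzero differential.

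\subsection{Volumes}\label{ss:vol}
A perfect complex $C$ over a commutative ring has a determinant $\det C$. This is an invertible module, multiplicative in cofiber sequences and invariant under quasi-isomorphism \cite{KM}. A \emph{volume} is a generator of $\det C$. An acyclic complex has the volume $1$.

Suppose that $C$ has a finite filtration whose quotients are shifts of a single complex $C'$ with $\chi(C')=0$, half of the shifts being even and half odd. The factors $(\det C')^{\pm1}$ then cancel, and $C$ acquires a volume that we call \emph{balanced}. It is $1$ if $C'$ is acyclic. If $\chi(C')=\chi(C'')=0$, a basis of $C''$ gives a balanced volume on $C'\otimes C''$. By the product formula for torsion, this volume does not depend on the basis and is preserved by quasi-isomorphisms of either factor.

Consider an exterior algebra on $\rho\ge2$ odd generators over a field. It has the balanced volume coming from
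\[
\Lambda(u_1,\dots,u_\rho)=\Lambda(u_1,\dots,u_{\rho-1})\otimes\Lambda(u_\rho).
\]
This does not depend on the ordered system of generators. Indeed, two systems differ by a parity preserving algebra automorphism. If it induces $\alpha$ on the indecomposables, then its alternating determinant is $\det\alpha$ raised to the power $\sum_j(-1)^j\binom{\rho-1}{j-1}=0$.

\begin{defn}\label{volume}
Let $X$ be a finitely dominated $H$-space of rank at least two with $\pi$ finite. The $\Q\pi$-complex $C^*(\tilde X;\Q)$ is acyclic at every nontrivial character, and has cohomology $H^*(X;\Q)$ at the trivial one. Let $v_X$ be the volume which is $1$ at the former and balanced at the latter.
\end{defn}

\subsection{Visible structures}\label{ss:vis}
Let $R$ be a commutative $\F_2$-algebra with trivial involution, and let $G$ be a finite abelian group. For a complex $C$ of $R[G]$-modules which is perfect over $R$, put
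\[
Q^q(C)=\big((C\otimes_R C)_{h\Sigma_2}\big)_{hG},\qquad
Q^v(C)=\big((C\otimes_R C)^{h\Sigma_2}\big)_{hG}.
\]
Elements of $\pi_dQ^q(C)$ and $\pi_dQ^v(C)$ are called \emph{quadratic} and \emph{visible} structures. The norm gives the symmetrization $1+T\colon Q^q\to Q^v$.

Let $L_d^s(R[G])$ and $VL^d_s(R[G])$ be the periodic cobordism groups of based Poincar\'e complexes of these two kinds, whose duality maps have torsion in the subgroup generated by $K_1(R)$ and $G$.

\begin{thm}[Weiss \cite{Weiss}; see also {\cite[\S\S9, 14, 15]{Ranicki}}]\label{weiss}
Assembly and symmetrization form a homotopy cartesian square. Thus there is a long exact sequence
\[
\cdots\to H_d(BG;\LL_\bullet(R))\to L^s_d(R[G])\oplus H_d(BG;\LL^\bullet(R))\to VL_s^d(R[G])\to\cdots
\]
\end{thm}

Here $\LL_\bullet$ and $\LL^\bullet$ are the quadratic and symmetric $L$-spectra of free modules. The statement is insensitive to the decoration, since the quadratic and visible Rothenberg sequences have the same third term.

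Classes coming from $H_d(BG;\LL^\bullet(R))$ are called \emph{assembled}. They are represented by complexes that are locally Poincar\'e over a simplicial complex mapping to $BG$. The visible signature of a closed manifold is an example. The symmetrization of the surgery obstruction of a normal map is the difference of the visible signatures of its source and target.

From now on $k$ is an algebraic closure of $\F_2$. If $R$ is $k$ or $k[\Z/2]$, then $\LL_\bullet(R)\simeq\LL_\bullet(k)$ is contractible, and so
\begin{equation}\label{split}
VL^d_s(R[G])=L_d^s(R[G])\oplus H_d(BG;\LL^\bullet(R)).
\end{equation}

\section{The surgery obstruction groups of an abelian group}\label{s:L}

Let $\pi$ be a finite abelian group. Regard its Sylow $2$-subgroup $G$ as a quotient. Suppose that $G$ is a product of $r$ nontrivial cyclic groups, $s$ of which have order two. For $d\equiv 3\bmod 4$, multiplying loops by the Kervaire form gives a homomorphism $\kappa_1\colon\pi\otimes\Z/2\to L'_d(\Z\pi)$.

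\begin{thm}[Wall \cite{WallVI}, Bak \cite{Bak}; see \cite{HT}]\label{wall}\
\begin{enumerate}[(a).]
\item For $d$ odd, $L'_d(\Z\pi)\to L'_d(\Z_2G)$ is injective. Moreover $L'_d(\Z)=0$, $L'_1(\Z[\Z/2])=0$, and $\kappa_1$ is injective.
\item For $d\equiv2\bmod4$, the kernel of the multisignature on $L'_d(\Z\pi)$ is $L_2(\Z)=\Z/2$.
\item For $d\equiv0\bmod4$, that kernel is an elementary abelian $2$-group of rank $2^r-1-r-\binom s2$, and it maps to zero in the projective group $L^p_d(\Z\pi)$. If $r=2$ and $s<2$, it is generated by the product of a torus with the Kervaire form.
\end{enumerate}
\end{thm}

The first assertion of (a) records two features of the calculation: the odd part of $\pi$ contributes only signatures, and the relative groups of $\Z G\to\Z_2G$ vanish in even degrees. The last assertion of (c) is the example of Morgan and Pardon for the quotient $\Z/2\times\Z/4$ (see \cite{HMTW}).

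\subsection{The discriminant}
Let $d$ be odd, and let $G[2]$ be the subgroup of elements of order at most two. The ring $kG$ is local, with involution $\bar g=g^{-1}$, and $L^h_*(kG)=L^h_*(k)=0$. The Rothenberg sequence therefore gives
\begin{equation}\label{roth}
L^s_d(kG)\cong\hat H^0\big(\Sigma_2;(kG)^\times/k^\times G\big).
\end{equation}

A class on the right is represented by a unit $w$ with $\bar w=\lambda gw$, where $\lambda\in k^\times$ and $g\in G$. The involution is trivial modulo the square of the augmentation ideal, so $\lambda=1$ and $g$ is a square. After multiplying $w$ by a square root of $g$ we may assume that $\bar w=w$.

The ring of symmetric elements, modulo the ideal of elements $x+\bar x$, is $k[G[2]]$. In this quotient every norm $a\bar a$ is a scalar. Sending $w$ to its image therefore defines a homomorphism
\[
\delta\colon L_d^s(kG)\to k[G[2]]^\times/k^\times G[2],
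\]
natural in $G$. Using \eqref{split}, extend $\delta$ to $VL_s^d(kG)$ by making it trivial on assembled classes. We also write $\delta$ for its composite with $L'_d(\Z\pi)\to L_d^s(kG)$.

\begin{prop}\label{kernel}
Let $\theta\in L'_d(\Z\pi)$, with $d$ odd. Then $\delta(\theta)$ is represented by a unit of $\F_2[G[2]]$. If $\delta(\theta)=1$, then $\theta=0$ when $d\equiv1\bmod 4$, and $\theta$ is in the image of $\kappa_1$ when $d\equiv3\bmod 4$.
\end{prop}

\begin{proof}
Since $L_d^h(\Z_2G)=L^h_d(\F_2)=0$, there is an exact sequence
\[
L^h_{d+1}(\Z_2G)\to\hat H^0\big(\Sigma_2;(\Z_2G)^\times/{\pm G}\big)\to L'_d(\Z_2G)\to0,
\]
in which the first map is the discriminant. As above, the image of $\theta$ is represented by a symmetric unit $w\in\Z_2G$. This proves the first assertion. Since $L_d'(\Z)=0$, we may divide $w$ by its augmentation.

Let $I$ and $\mm$ be the augmentation ideal and the maximal ideal of $\Z_2G$. Suppose $\delta(\theta)=1$. After multiplying by an element of $G[2]$, we have
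\[
w=w(x):=1+x+\bar x\quad\text{for some }x\in I.
\]
We claim that, modulo norms, $w(x)$ depends only on the class of $x$ in $I/\mm I\cong G\otimes\Z/2$. First,
\[
w(x)w(x')=w\big(x+x'+x(x'+\bar x')\big).
\]
Next let $z=\sum a_i(g_i-1)$, with $a_i\in\mm^j$ and $j\ge1$. Since $(g-1)(g^{-1}-1)=(1-g)+(1-g^{-1})$, we have $z\bar z=y+\bar y$ with $y\in\mm^{2j}I$. So $w(z+y)$ is the norm of $1+z$. Multiplying by this norm replaces $x$ by an element congruent to $x+z$ modulo $\mm^{j+1}I$. The claim follows by successive approximation.

Thus $\theta$ is represented by $w=g+g^{-1}-1$, where only the class of $g$ in $G\otimes\Z/2$ matters. By Theorem \ref{wall}(a), the kernel of $\delta$ has at most $2^r$ elements. If $d\equiv3\bmod 4$, it contains the $2^r$ elements of the image of $\kappa_1$, because the Kervaire form is hyperbolic over $k$.

Let $d\equiv1\bmod 4$, and suppose that $g$ survives in some quotient $\Z/2$ of $G$. Since $L_1'(\Z[\Z/2])=0$, the value of $w$ at the sign character is, up to sign and squares, the determinant of a nonsingular alternating form over $\Z_2$. Such a determinant is a square. But the value is $-3$, and neither $3$ nor $-3$ is a $2$-adic square. So $g$ is trivial in $G\otimes \Z/2$, and $\theta=0$.
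\end{proof}

\section{Proof of Theorem \ref{A} and Addendum \ref{B}}\label{s:A}

We assume Theorems \ref{C} and \ref{D}.

\begin{proof}[Proof of Theorem \ref{A}]
First let $X$ be finitely dominated with $\pi$ finite. We may assume that its rank is at least two, so that $d\ge6$. Give $X$ the structure of Theorem \ref{C}. Choose a degree one normal map $f\colon M\to X$ from a framed smooth manifold, with obstruction $\theta\in L'_d(\Z\pi)$.

The obstructions of the topological normal maps with target $X$ fill out a coset of the image of the assembly map
\begin{equation}\label{assembly}
H_d(X;\LL_\bullet(\Z)\langle1\rangle)\to L_d^h(\Z\pi)
\end{equation}
\cite[\S17]{Ranicki}. So it suffices to show that $\theta$ maps into this image. In the appropriate dimensions, the image contains the products of the Kervaire form with a point, a circle or a torus mapping to $X$. Any two loops in $X$ span a torus, by multiplication.

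If $d$ is odd, Theorem \ref{D} finishes the proof. If $d$ is even, the multisignature of $\theta$ vanishes. Indeed, $M$ is a closed manifold of signature zero, while $H^*(\tilde X;\mathbb R)$ is an exterior algebra on which $\pi$ acts trivially. Now apply Theorem \ref{wall}(b) if $d\equiv2\bmod 4$, and Theorem \ref{wall}(c) if $d\equiv0\bmod 4$ and $r\le2$.

For $d\equiv0\bmod 4$ and any $r$, the image of $\theta$ in $L_d^p(\Z\pi)$ is zero. Hence $f\times S^1$ has trivial obstruction in $L^h_{d+1}(\Z[\pi\times\Z])$ \cite{PR}. So in all cases $X\times S^1$ is homotopy equivalent to a closed manifold.

Finally, suppose that $\pi$ has free rank $n\ge1$. Let $X'$ be the covering that belongs to the torsion subgroup. Multiplying $n$ loops gives a map $T^n\to X$, and a further multiplication gives a homotopy equivalence $X'\times T^n\to X$. So $X'$ is a finitely dominated $H$-space with finite fundamental group, and the previous paragraph applies to it.
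\end{proof}

\begin{proof}[Proof of Addendum \ref{B}]
Again we may assume that the rank is at least two. In each of the three cases $\theta=0$, by Theorems \ref{D} and \ref{wall}(c). So $X$ is homotopy equivalent to a stably parallelizable smooth manifold. Its Euler characteristic is zero. Its total mod $2$ Betti number is a power of two which is at least $4$, so in odd dimensions its semicharacteristic is even. Such a manifold is parallelizable \cite{BK}.
\end{proof}

\section{A Hopf algebra toolbox}\label{s:tool}

\begin{defn}
A triple $(H,\beta,S)$ is \emph{admissible} if $H$ is a Hopf algebra with differential $\beta$, $S$ is a subalgebra generated by primitive cycles of degree two, and
\begin{enumerate}[(i).]
\item $H$ is generated by $S$, elements of odd degree and boundaries;
\item the square of every element of odd degree is a boundary.
\end{enumerate}
\end{defn}

Quotients by differential Hopf ideals are again admissible.

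\begin{lem}\label{homology}
If $(H,\beta,S)$ is admissible, then its homology $H(H)$ is the tensor product of the image of $S$ with an exterior algebra on odd generators.
\end{lem}

\begin{proof}
By (ii), odd classes in $H(H)$ have square zero. By \S\ref{ss:hopf} it is enough to show that $H(H)$ is generated by $S$ and odd classes. We use induction on $\dim H$, the case $\beta=0$ being clear.

Let $x$ be a non-cycle of least degree. By (i) its degree is odd. The element $w=\beta x$ is primitive and generates a sub-Hopf algebra $F=\F_p[w]/(w^q)$, with $q\ge 2$. By induction the lemma holds for $H'=H/wH$.

Filtering $H$ by powers of $w$ gives a spectral sequence of Hopf algebras with
\[
E_1=F\otimes H(H'),\qquad d_1=w\partial.
\]
Here $\partial$ is an odd derivation of $H(H')$, with $\partial x=1$ and $\partial S=0$.

Since $d_1$ is a coderivation, $\Delta\partial=(\partial\otimes1)\Delta$. Hence $\partial^2=(\epsilon\partial^2\otimes1)\Delta$, where $\epsilon$ is the counit. The functional $\epsilon\partial^2$ has even degree and vanishes on decomposables and on $S$. So it is zero, and $\partial^2=0$.

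From $\partial^2=0$, $x^2=0$ and $\partial x=1$ we get $H(H')=\ker\partial\oplus x\ker\partial$. In particular, the algebra $\ker\partial\cong H(H')/(x)$ is generated by $S$ and odd classes, and
\[
E_2=\ker\partial\,\oplus\, w^{q-1}x\ker\partial .
\]
So $E_2$ is generated by $S$ and odd classes, and its odd classes have square zero. It is therefore admissible, and it is smaller than $H$. By induction the same holds for every later page. Lifting generators of $E_\infty$ completes the proof.
\end{proof}

In particular, $H(H\dq S)$ is exterior on odd generators.

\begin{lem}\label{transgress}
If $(H,\beta,S)$ is admissible, then $H(H\dq S)$ is generated by the images of odd elements $\xi\in H$ with $\beta\xi\in S$.
\end{lem}

\begin{proof}
Let $n$ be odd, and suppose that such elements $\xi_j$ have been found for the exterior generators of degree less than $n$. Let $\cM=S\otimes\Lambda(\xi_j)$ be the Koszul complex on the elements $\beta\xi_j$. Sending square-free monomials to products defines an $S$-linear chain map $f\colon\cM\to H$.

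Both complexes are free over $S$. The map $f\otimes_S\F_p$ is injective on homology, and bijective below degree $n$. Filter the cone of $f$ by powers of the augmentation ideal of $S$, which begins in degree two. We obtain:
\begin{enumerate}[(a).]
\item $H(f)$ is bijective below degree $n$ and injective in degree $n$;
\item modulo decomposables, each generator of $H(H\dq S)$ of degree $n$ is represented by some $\xi\in H$ with $\beta\xi=f(\kappa)$, where $\kappa$ is a cycle of $\cM$.
\end{enumerate}

Let $J\subset S$ be the ideal generated by the $\beta\xi_j$, and let $J'$ be the kernel of $S\to H(H)$. By (a) these agree in degrees at most $n$. The Hopf ideal $J'$ is generated by primitives, that is, by $p^i$-th powers of linear forms. Hence so is $J$. Two filtrations of a vector space can be split simultaneously, so there are coordinates in which
\[
S=\F_p[y_i]/(y_i^{q_i}),\qquad J=(y_i^{m_i}),\qquad m_i\le q_i.
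\]

Make an $S$-linear change of the $\xi_j$ so that the nonzero $\beta\xi_j$ are exactly the nonzero $y_j^{m_j}$, and define $f$ using the new elements. Statements (a) and (b) still hold. Now $H(\cM)=(S/J)\otimes\Lambda(\eta_j)$, where $\eta_j=y_j^{q_j-m_j}\xi_j$ if $\beta\xi_j\ne0$, and $\eta_j=\xi_j$ otherwise. The map $f$ takes square-free monomials in the $\eta_j$ to products. Since odd squares vanish in $H(H)$, the map $H(f)$ is multiplicative.

By (a), the $\eta_j$ of degree at most $n$ are independent modulo decomposables in $H(H)$. By Lemma \ref{homology}, their square-free monomials are then independent over $S/J'$. It follows that the kernel of $H(f)$ in degree $n+1$ lies in $S/J$. So the cycle $\kappa$ of (b) is homologous in $\cM$ to an element of $S$. Subtracting an element of $f(\cM)$ from $\xi$ gives $\beta\xi\in S$.
\end{proof}

\section{A model for the cochains}\label{s:model}

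Let $X$ be a finitely dominated $H$-space with $\pi$ finite. Fix a prime $p$, and let $G$ be the Sylow $p$-subgroup of $\pi$, regarded as a quotient. Let $\cA$ be the complex of $\Z_p$-cochains on the $G$-cover of $X$; it is quasi-isomorphic to $C^*(\tilde X;\Z_p)$.

We work in the derived category of $\Z_pG$-modules, with the diagonal action on tensor products over $\Z_p$. Then $\cA$ is an $E_\infty$-algebra, and maps $\Z_p[-n]\to\cA$ correspond to elements of $H^n(X;\Z_p)$. In this section a bar over a complex denotes reduction mod $p$.

\subsection{The model mod $p$}
Put $H=H^*(X;\F_p)$. A decomposition $G=G_1\times\dots\times G_r$ into nontrivial cyclic groups gives classes $x_i\in H^1(BG;\F_p)$ and $y_i\in H^2(BG;\Z_p)$. We use the same names for their images and reductions. In $H$ these classes are primitive and linearly independent.

Let $S\subset H$ be generated by the $y_i$, let $A\subset H$ be generated by $S$ and the $x_i$, and put
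\[
W=H\dq A .
\]
The span of the $y_i$ has one filtration by the orders of characters of $G$, and another by heights in $H$. Splitting both at once, we may choose the decomposition of $G$ so that
\[
S=\F_p[y_1,\dots,y_r]/(y_1^{q_1},\dots,y_r^{q_r}),
\]
where each $q_i>1$ is a power of $p$. By \S\ref{ss:hopf}, $A$ is free over $S$ on the square-free monomials in the $x_i$. Thus $A$ is the cohomology of the product of lens spaces
\[
L=\prod_i S^{2q_i-1}/G_i .
\]

Let $\bar K_i=C^*(S^{2q_i-1};\F_p)$, with $G$ acting through $G_i$. This is the cone of $y_i^{q_i}\colon\F_p[-2q_i]\to\F_p$. So the unit of $\bar\cA$ extends to $\bar K_i$.

\begin{lem}\label{modp}
Choose any such extensions, and any graded subspace $V\subset H$ that maps isomorphically onto $W$. Then the product map
\[
\bar K_1\otimes\dots\otimes\bar K_r\otimes V\to\bar\cA
\]
is an equivalence.
\end{lem}

\begin{proof}
On $H^*(BG;-)$ it induces the isomorphism $A\otimes V\to H$. Since $G$ is a $p$-group, this functor detects equivalences of bounded complexes of finite $\F_pG$-modules.
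\end{proof}

\begin{lem}\label{adm}
The triple $(H,\beta,S)$ is admissible.
\end{lem}

\begin{proof}
Condition (ii) is trivial for odd $p$. For $p=2$ it follows from $x^2=Sq^1Sq^{|x|-1}x$. For (i) we must show that the even indecomposables of $W$ are represented by boundaries. By Lemma \ref{modp}, $H^*(\tilde X;\F_p)$ contains $W$, and is free over it on the square-free monomials in classes $\zeta_i$ of degree $2q_i-1$.

If $p$ is odd, then $H^*(\tilde X;\F_p)=W\otimes\Lambda(\zeta_i)$. By Theorem \ref{LK}, each even indecomposable is the Bockstein of an indecomposable of degree $1\bmod 2p$. The latter comes from $W$, since $|\zeta_i|\equiv-1\bmod 2p$.

Let $p=2$. The class $\zeta_i$ transgresses to $y_i^{q_i}$, and $Sq^{2q_i-2}y_i^{q_i}=0$ in $H^*(BG;\F_2)$. Hence $Sq^{2q_i-2}\zeta_i$ comes from $X$, and so $\zeta_i^2\in\beta W$. The algebra $H^*(\tilde X;\F_2)$ is obtained from $W$ by adjoining square roots of these elements. They therefore span the kernel of $QW\to QH^*(\tilde X;\F_2)$. By Theorem \ref{LK}, this kernel contains all of $QW^{\rm even}$.
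\end{proof}

\subsection{Integral lifts}
Let $(E_j,\beta_j)$ be the Bockstein spectral sequence of $X$, with $E_1=H$, and let $S_j\subset E_j$ be the image of $S$. By Lemmas \ref{adm} and \ref{homology} and induction, every $(E_j,\beta_j,S_j)$ is admissible, and
\begin{equation}\label{pages}
E_j=S_j\otimes(\text{an exterior algebra on odd generators})\qquad(j\ge2).
\end{equation}

Write $H_{\Z}=H^*(X;\Z_p)$, and let $\tilde\beta\colon H\to H_{\Z}$ be the integral Bockstein. Recall that the kernel of $H_{\Z}\to E_j$ is $pH_{\Z}+\ker p^{j-1}$. A class $u\in H$ survives to $E_j$ if and only if $\tilde\beta u=p^{j-1}\kappa$ for some $\kappa$, and then $\kappa$ represents $\beta_ju$. Let $\Pi\subset H_{\Z}$ be the $\Z_p$-subalgebra generated by the $y_i$.

\begin{lem}\label{pure}
$\Pi$ is an additive direct summand of $H_{\Z}$.
\end{lem}

\begin{proof}
Assume this below degree $n>0$. As $\Pi^n$ is finite, it suffices to show that it is a pure subgroup. Let $a=p^j\kappa\in\Pi^n$, with $j\ge1$.

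The class $\bar\Delta a$ lies in $\Pi^{<n}\otimes\Pi^{<n}$. By induction and the K\"unneth theorem, this is a direct summand of $H^*(X\times X;\Z_p)$. So $\bar\Delta\kappa$ differs from one of its elements by a class killed by $p^j$. The image $\kappa'\in E_{j+1}$ of $\kappa$ therefore satisfies $\bar\Delta\kappa'\in S_{j+1}\otimes S_{j+1}$.

Let $\lambda$ be the projection onto $E_{j+1}\dq S_{j+1}$. We may assume that $n$ is even. Then $\lambda\kappa'$ is an even primitive, and so vanishes. Hence $(\lambda\otimes1)\Delta\kappa'=1\otimes\kappa'$. Using \eqref{pages}, write $\kappa'=\sum a_\eta\eta$, with $a_\eta\in S_{j+1}$ and $\eta$ an exterior monomial. The monomials of largest degree that occur contribute $\sum\eta\otimes a_\eta$ to the left side, and no other term can cancel this. So $\kappa'\in S_{j+1}$.

Thus $\kappa\in\Pi+pH_{\Z}+\ker p^j$, and $a\in p^j\Pi+p^{j+1}H_{\Z}$. Repeat the argument with the remainder. No nonzero torsion class is divisible by a sufficiently high power of $p$, so $a\in p^j\Pi$.
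\end{proof}

Call an odd class $u\in H$ \emph{transgressive} if $\tilde\beta u\in\Pi$. In each degree these classes form a subspace, which contains the reductions of integral classes.

\begin{lem}\label{gens}
$H(W)$ is the exterior algebra on the images of transgressive classes $u_1,\dots,u_l$.
\end{lem}

\begin{proof}
We begin with an observation.
\begin{itemize}
\item[$(*)$] If an odd class $u$ survives to $E_j$ and $\beta_ju\in S_j$, then $u$ is the sum of a transgressive class and a class that survives to $E_{j+1}$.
\end{itemize}
Indeed, $\tilde\beta u\in\Pi+p^jH_{\Z}$. Its component in a complement of $\Pi$ is divisible by $p^j$ and killed by $p$. So this component is $\tilde\beta u'$, where $u'$ survives to $E_{j+1}$, and $u-u'$ is transgressive.

Next we show that, for $j\ge2$, every odd class of $E_j$ has a transgressive representative modulo decomposables. This is clear for large $j$, and we use descending induction. The differential of $E_j\dq S_j$ vanishes by \S\ref{ss:hopf}. So by Lemma \ref{transgress} we need only treat classes with $\beta_ju\in S_j$, and by $(*)$ only cycles. By the inductive hypothesis, a cycle is the sum of a transgressive class, a decomposable and a boundary. Boundaries have integral representatives, so the assertion follows.

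Now apply Lemma \ref{transgress} and $(*)$ with $j=1$, and then the assertion for $j=2$. This shows that $H(H\dq S)$ is generated by transgressive classes.

Finally, filter $H\dq S$ by powers of the ideal $(x_1,\dots,x_r)$. The first page of the resulting spectral sequence is $\Lambda(x_i)\otimes H(W)$. It is exterior on odd generators by Lemma \ref{homology}, so the spectral sequence collapses. Hence $H(H\dq S)\to H(W)$ is onto.
\end{proof}

Call a complex \emph{spherical} if it is the cone of a map $\Z_p[-2n]\to\Z_p$, with $n>0$.

\begin{prop}\label{model}
There are spherical complexes $K_i$ and $U_j$, and a finite sum $N$ of Moore complexes $\Z_p\xrightarrow{p}\Z_p$ with trivial action, together with maps to $\cA$, such that:
\begin{enumerate}[(i).]
\item the maps from the $K_i$ and $U_j$ extend the unit, and $K_i$ reduces to $\bar K_i$;
\item the complex $P=(U_1\otimes\dots\otimes U_l)\oplus N$ reduces to a subspace $V\subset H$ as in Lemma \ref{modp};
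\item the product map $K\otimes P\to\cA$ is an equivalence, where $K=K_1\otimes\dots\otimes K_r$;
\item if $l=0$, then $N=0$ and $K_i=C^*(S^{2q_i-1};\Z_p)$.
\end{enumerate}
\end{prop}

\begin{proof}
The class $y_i^{q_i}$ is divisible by $p$ in $H_{\Z}$. By Lemma \ref{pure}, it equals $pa_i$ for some polynomial $a_i$ in the $y$'s. Let $K_i$ be the cone of $y_i^{q_i}-pa_i\in H^*(BG;\Z_p)$. The unit of $\cA$ extends to $K_i$.

Write $\tilde\beta u_j=b_j$, with $b_j$ a polynomial in the $y$'s, and let $U_j$ be the cone of $pb_j$. The class $u_j$ is the reduction of a cochain with coboundary $pb_j$. This cochain defines a map $U_j\to\cA$, whose reduction is $(1,u_j)\colon\F_p\oplus\F_p[-|u_j|]\to\bar\cA$.

Choose classes $v_t\in H$ so that the $v_t$, the $\beta v_t$ and the square-free monomials in the $u_j$ project to a basis of $W$. Each $v_t$ defines a map from a Moore complex to $\cA$, and we let $N$ be their sum. This gives (i) and (ii). Statement (iii) follows from Lemma \ref{modp} and Nakayama's lemma.

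Suppose that $l=0$, so that $\chi(W)=1$. If $W$ were nontrivial, it would have an odd generator by Lemma \ref{adm}, and its Euler characteristic would be zero. So $W=\F_p$, $N=0$ and $H=A$.

We claim that every $G_i$ then has order $p$. Otherwise $y=y_i$ still has height $q=q_i$ in $E_2=H(A)$. Apply $\bar\Delta$ to $y^q=pa_i$ and divide by $p$. This gives
\[
\sum_{0<m<q}\frac1p\binom qm\, y^m\otimes y^{q-m}=\bar\Delta a_i\quad\text{in }E_2\otimes E_2.
\]
The coefficient of $y^{q/p}\otimes y^{q-q/p}$ is nonzero on the left and zero on the right, a contradiction. So $pa_i=0$ in $H^*(BG;\Z_p)$, which proves (iv).
\end{proof}

\section{Proof of Theorem \ref{C}}\label{s:C}

We first show that $v_X$ generates $\det C^*(\tilde X;\Z)$. This may be checked at one prime $p$ at a time. The ring $\Z_p\pi$ is the product of $\Z_pG$ with a ring over which the cochains are acyclic. So we need only consider $\cA\simeq K\otimes P$.

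The complex $K$ is perfect over $\Z_pG$, because its reduction is perfect. Its Euler characteristic is $0$ if $r\ge1$, and $1$ if $r=0$. Rationally, the spherical complexes split and $N$ is acyclic. So the $K_i$ and $U_j$ provide exterior generators for $H^*(X;\Q_p)$, and $r+l\ge2$.

\subsection{The case $l\ge1$}
Put $C'=K\otimes U_1\otimes\dots\otimes U_{l-1}$. This is a perfect complex with $\chi(C')=0$, and
\[
\cA\simeq (C'\otimes U_l)\oplus(K\otimes N).
\]
The first summand is an extension of an odd shift of $C'$ by $C'$, so it has a balanced volume over $\Z_pG$. After inverting $p$, this volume is $v_X$ by \S\ref{ss:vol}.

The second summand is rationally acyclic, with torsion $p^{\pm e\chi(K)}$. Here $e$ counts the Moore summands of $N$ with the sign of their degree. If $r\ge1$, this torsion is $1$.

If $r=0$, we show that $e=0$. In this case $H=H^*(\tilde X;\F_p)$. If $H$ had just one odd generator $x$, then by Theorem \ref{LK} it would be generated by $x$ and $\beta x$, with $x^2=0$. Then $E_2$ would have dimension two, which is impossible. So the Poincar\'e polynomials of $H$ and of $E_2$ are both divisible by $(1+z)^2$. Their difference is $(1+z)\sum_t z^{|v_t|}$. Hence the sum vanishes at $z=-1$, that is, $e=0$.

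\subsection{The case $l=0$}
Now $r\ge2$, and $\cA$ is the external tensor product of the cochain complexes of the spheres $S^{2q_i-1}$ with their free $G_i$-actions. Its cellular basis gives the balanced volume on $(K_1\otimes\dots\otimes K_{r-1})\otimes K_r$. This volume is preserved when the two factors are replaced by their rational cohomology, so it is $v_X$.

\subsection{Conclusion}
The ring $\Z\pi$ is commutative of dimension one, so the determinant identifies $\tilde K_0(\Z\pi)$ with its Picard group. The finiteness obstruction of $X$ therefore vanishes. Every Whitehead torsion is realized by a change of finite structure, so we may choose a finite complex whose cellular basis gives $v_X$, up to $\pm\pi$.

The determinant of the torsion of its duality map is a unit of $\Z\pi$. It is $\pm1$ at each nontrivial character. At the trivial character, duality pairs the monomial basis with itself, up to signs and a common scalar. The scalar enters the torsion with exponent $\chi(X)=0$, so the value there is also $\pm1$. A unit of finite order in $\Z\pi$ lies in $\pm\pi$, by Higman's theorem. So $X$ is weakly simple.\qed

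\medskip

We record what the proof says mod $p$. For $l\geq 1$ both volumes in the next statement are balanced, and for $l=0$ both are cellular.

\begin{lem}\label{redvol}
Let $r\ge1$. Under the equivalence $\bar\cA\simeq\bar K\otimes V$ of Proposition \ref{model}, the volume $v_X$ reduces to the one given by the cells of $L$ and a basis of $V$, up to scalars and elements of $G$.\qed
\end{lem}

\section{Proof of Theorem \ref{D}}\label{s:D}

In this section $p=2$, $d$ is odd, and all complexes have coefficients in $k$. By Proposition \ref{kernel} it suffices to prove that $\delta(\theta)=1$. We may assume that $r\ge1$. Let $g_i$ be the element of order two in $G_i$.

\subsection{Changing a visible structure in one direction}
Write $G=G_i\times G'$, and put
\[
Q^{(i)}(C)=\Big(\big((C\otimes C)_{hG_i}\big)^{h\Sigma_2}\Big)_{hG'}.
\]
There is a natural map $Q^v(C)\to Q^{(i)}(C)$.

\begin{lem}\label{perturb}
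Let $(C,\phi)$ be a simple visible Poincar\'e complex of dimension $d$ over $kG$. Suppose that $\phi'\in\pi_dQ^v(C)$ has the same image as $\phi$ in $\pi_dQ^{(i)}(C)$. Then $(C,\phi')$ is a simple Poincar\'e complex, and for some $c\in k$
\[
\delta(C,\phi')=\delta(C,\phi)\cdot\big(1+c(1+g_i)\big).
\]
\end{lem}

\begin{proof}
The duality maps of $\phi$ and $\phi'$ are homotopic, which gives the first assertion.

Let $\hat Q(C)$ and $\hat Q^{(i)}(C)$ be the cofibers of the maps from $Q^q(C)$ to $Q^v(C)$ and to $Q^{(i)}(C)$. They are obtained by replacing the homotopy fixed points of $\Sigma_2$ by the Tate construction, so they are exact functors of $C$. Since $g_i=g_i^{-1}$, the operator $g_i\otimes1$ commutes with $\Sigma_2$ on the $G_i$-coinvariants of $C\otimes C$. It gives a map
\[
(1,g_i)\colon\hat Q(C)\oplus\hat Q(C)\to\hat Q^{(i)}(C).
\]
This is an equivalence for $C=kG$, because the fixed points of $\Sigma_2$ on $(G\times G)/G_i$ are the classes $[a,a]$ and $[g_ia,a]$. So it is an equivalence for every perfect $C$. Consequently,
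\[
\phi'=\phi+(1+T)(g_i\,\partial w)
\]
for some $w\in\pi_{d+1}\hat Q(C)$, where $\partial w\in\pi_dQ^q(C)$ is its boundary.

Let $\gamma$ generate a new group of order two. Put $R=k[\langle\gamma\rangle]$ and $\Gamma=\langle\gamma\rangle\times G$. On the $k\Gamma$-complex $C\otimes R$, consider the visible structures
\[
\Phi=\phi\otimes1,\qquad\Phi'=\phi\otimes1+(1+T)(\gamma\,\partial w).
\]
The retraction $\Gamma\to G$ with $\gamma\mapsto g_i$ carries them to $\phi$ and $\phi'$. By \eqref{split}, the difference of their classes in $VL_s^d(k\Gamma)$ is the sum of a quadratic class $\eta$ and an assembled class.

Now regard $k\Gamma$ as $R[G]$. The visible structures over the ground ring $R$ form an $R$-module, the map $1+T$ is $R$-linear, and $(1+T)\partial w=0$. So $\Phi$ and $\Phi'$ have the same class in $VL^d_s(R[G])$. A class assembled over $B\Gamma$ from $k$ is assembled over $BG$ from $R$. Applying \eqref{split} over $R$, we find that $\eta$ vanishes in $L_d^s(R[G])$.

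In this last group torsion is measured modulo $R^\times G$. By the corresponding form of \eqref{roth}, a symmetric unit representing $\eta$ is therefore a norm times an element of $R^\times G[2]$. So $\delta(\eta)$ is represented by $1+c(1+\gamma)$ for some $c\in k$. Apply the retraction $\Gamma\to G$.
\end{proof}

\subsection{The visible structure of $X$}
Write $DY=(Y\otimes Y)_{h\Sigma_2}$ for a complex $Y$. Keep the notation $\cA$, $K_i$, $K$ and $V$ for the complexes of Proposition \ref{model}, now with coefficients in $k$. Thus $K_i$ is the cochain algebra of $S^{n_i}$, where $n_i=2q_i-1$. We have maps $f_i\colon K_i\to\cA$ which preserve units but need not preserve products, and we identify $\cA$ with $K\otimes V$.

Let $C$ be the $k$-dual of $\cA$. Any map $\mu'\colon D\cA\to\cA$ determines a visible structure $\phi(\mu')$ on $C$: dualize $\mu'$, take homotopy orbits under $G$, and evaluate on $[X]\in\pi_dC_{hG}$. The visible signature of $X$ is represented by $\phi(\mu)$, where $\mu$ comes from the $E_\infty$-structure.

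By the Cartan formula, $\mu$ is the composite
\begin{equation}\label{cartan}
D(K_1\otimes\dots\otimes K_r\otimes V)\to DK_1\otimes\dots\otimes DK_r\otimes DV\to\cA^{\otimes(r+1)}\to\cA .
\end{equation}
The $i$-th factor of the middle map is $\mu\circ Df_i$. We will replace these factors, one at a time, by $f_i\circ\mu_i$, where $\mu_i\colon DK_i\to K_i$ is the product of the sphere.

\begin{lem}\label{replace}
The $i$-th replacement does not change the image of the visible structure in $\pi_dQ^{(i)}(C)$.
\end{lem}

\begin{proof}
The cofiber of the unit $k\to K_i$ is $k[-n_i]$. The fiber of $DK_i\to D(k[-n_i])$ is the complex of homotopy orbits of the pushout $(K_i\otimes k)\cup_{k\otimes k}(k\otimes K_i)$. On this pushout, the product of a unital $E_\infty$-algebra is the fold map, which is natural for maps that preserve units. So $\mu\circ Df_i-f_i\circ\mu_i$ factors through $D(k[-n_i])$.

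Write $C=C_i\otimes Y$, where $C_i$ is the cellular chain complex of $S^{n_i}$. The group $G_i$ acts trivially on $Y$, and $G'$ acts trivially on $C_i$. By naturality of the first map in \eqref{cartan}, the change in the visible structure comes from $Q^v(k[n_i]\otimes Y)$. Here $k[n_i]\to C_i$ is the inclusion of the fundamental cycle.

It remains to see that
\[
(k[n_i]\otimes k[n_i])_{hG_i}\to(C_i\otimes C_i)_{hG_i}
\]
is $\Sigma_2$-equivariantly null. The action on $C_i\otimes C_i$ is free, so the map factors through the induced map of strict coinvariants. That map sends the generator to $|G_i|$ times the fundamental cycle of $(S^{n_i}\times S^{n_i})/G_i$, which is zero.
\end{proof}

Let $\mu'$ be the result of making all $r$ replacements.

\begin{lem}\label{local}
The class of $(C,\phi(\mu'))$ in $VL^d_s(kG)$ is assembled.
\end{lem}

\begin{proof}
The complex $DV$ has trivial action. The map $DV\to\cA$ is therefore determined by a linear map from its cohomology to $H^*(X;k)=A\otimes V$. Write this map as $\sum_a a\otimes m_a$, where $a$ runs over the monomial basis of $A=H^*(L)$ and $m_a\colon DV\to V$. Then
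\[
\mu'=\sum_a(a\cdot\mu_K)\otimes m_a,
\]
where $\mu_K$ is the product on the cochains of the $G$-cover of $L$.

The class $[X]$ is $[L]\times\omega$, where $\omega$ is dual to the top class of $V$. For $h\in H_*(L;k)$, let $\phi_h$ be the visible structure on the chains of the cover of $L$ defined by $h$ and the diagonal. Then
\[
\phi(\mu')=\sum_a\phi_{a\cap[L]}\otimes\omega m_a .
\]

Triangulate $L$. The diagonal and its higher homotopies can be chosen to be carried by simplices. So each $\phi_h$ is the assembly of a local symmetric structure over $L$, and the same is then true of the sum.

A class $a$ of positive degree vanishes on every cell. Hence, on local homology, the duality map is given by the term $a=1$ alone. This term is the product of the local duality of the manifold $L$ with the pairing $\omega m_1$. The latter is the product pairing of the Hopf algebra $W$, which is nonsingular. So the complex is locally Poincar\'e over $L$. By Lemma \ref{redvol}, its local basis gives the volume of $X$.
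\end{proof}

\subsection{Conclusion}
The visible signature of the source of the normal map is assembled, so $\delta(\theta)$ is inverse to $\delta(C,\phi(\mu))$. By Lemmas \ref{perturb}, \ref{replace} and \ref{local}, it is represented by a unit
\[
w=\prod_{i=1}^r\big(1+c_i(1+g_i)\big),\qquad c_i\in k.
\]
By Proposition \ref{kernel} it is also represented by a unit of $\F_2[G[2]]$. Both units have augmentation $1$, so they differ by an element of $G[2]$. Hence $w$ itself lies in $\F_2[G[2]]$.

The square-free monomials in the elements $1+g_i$ form a basis of this ring, and $c_i$ is the coefficient of $1+g_i$ in $w$. So $c_i\in\F_2$, and the $i$-th factor of $w$ is $1$ or $g_i$. Thus $w\in G[2]$ and $\delta(\theta)=1$.\qed

\end{document}
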